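\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\aj}{\operatorname{aj}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}

\title[Torsion divisors and Griffiths groups]{Torsion divisors and infinite torsion in Griffiths groups}
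\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth complex projective variety and let $C$ be a very general curve of genus three. We prove that an infinite direct sum of copies of $\NS(X)_{\tors}$ is a direct summand of the third Griffiths group of $X\times JC$. We also find the exact range of Schreieder's injectivity theorem: it holds for all varieties over an algebraically closed field $\kappa\subset \C$ if and only if the Enriques surface is not defined over $\kappa$. A similar criterion holds for torsion divisors on every variety of irregularity zero.
\end{abstract}

\maketitle

\section{Introduction}

For a smooth complex projective variety $X$, let $A^i(X)$ be the group of codimension $i$ cycles modulo algebraic equivalence. The Griffiths group $\Griff^i(X)\subset A^i(X)$ consists of the homologically trivial classes. Schoen \cite{schoen-torsion} found the first torsion elements in these groups and raised the problem of whether the torsion is always finite.

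Schreieder \cite{Sch} showed that it is not. He proved that $\Griff^3(X\times JC)$ has infinite $2$-torsion if $C$ is a very general plane quartic and $X$ is a very general Enriques surface. The cycles are products of $K_X$ with classes in $\Griff^2(JC)/2$, a group which is infinite by Totaro \cite{totaro}. Alexandrou \cite{Ale} obtained infinite $n$-torsion for each $n$ by constructing suitable surfaces with $\NS(X)_{\tors}\simeq \Z/n$; see \cite{AZ} for higher Chow groups. Both proofs need a degeneration of $X$ in which a Brauer class extends over the total space and vanishes on each component of the special fibre. Earlier, Soul\'e and Voisin \cite{SV} had multiplied torsion divisors with cycles on Koll\'ar's hypersurfaces, which gives finitely many torsion classes.

\subsection{Main result}

Our first theorem removes all assumptions on $X$.

\begin{theorem}\label{thm:JC}
Let $X$ be a smooth complex projective variety and let $C\subset\CP^2_\C$ be a quartic curve that is very general with respect to $X$. Then there are classes $z_1,z_2,\ldots\in\Griff^2(JC)$ such that
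$$
\bigoplus_{j\geq 1}\NS(X)_{\tors}\longrightarrow \Griff^3(X\times JC),\qquad (\lambda_j)\longmapsto \sum_j\lambda_j\times z_j
$$
is split injective.
\end{theorem}

The condition on $C$ is that its moduli point is generic over a countable field of definition of $X$. The theorem applies to every Enriques surface, including those over $\Q$. It also applies to rigid varieties, such as fake projective planes. A version for cycles of any codimension on $X$ is Theorem \ref{thm:independent} below.

\subsection{A sharp injectivity theorem}

The main result of \cite{Sch} concerns an arbitrary second factor $Y$. It says that multiplication with $K_X$ is injective on $A^i(Y)/2$ if the Enriques surface $X$ avoids countably many proper subvarieties of the ten-dimensional moduli space. One would like to drop this condition as well. We show that this is impossible, and we find the precise condition.

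A \emph{classical Godeaux surface} is the quotient of a smooth quintic in $\CP^3$ by a free action of $\Z/5$.

\begin{theorem}\label{thm:Enriques}
Let $\kappa\subset\C$ be an algebraically closed subfield. Let $X$ be a complex Enriques surface and $\ell=2$, or a classical Godeaux surface and $\ell=5$. Let $\lambda$ generate $\NS(X)_{\tors}\simeq\Z/\ell$. The following are equivalent:
\begin{enumerate}
\item $X$ is not defined over $\kappa$;
\item for all smooth projective varieties $Y$ over $\kappa$ and all $i$, the map
$$A^i(Y)/\ell\longrightarrow A^{i+1}(X\times Y)/\ell,\qquad z\longmapsto\lambda\times z$$
is injective;
\item for all smooth projective varieties $Y$ over $\kappa$, the map $A^2(Y)/\ell\to A^3(X\times Y)$, $z\mapsto \lambda\times z$ is injective.
\end{enumerate}
\end{theorem}

Every variety is defined over a countable field, so we get:

\begin{corollary}\label{cor:countable}
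For a given smooth complex projective variety $Y$, multiplication with $K_X$ embeds $A^i(Y)/2$ into $A^{i+1}(X\times Y)/2$ for all but countably many Enriques surfaces $X$. On the other hand, for every Enriques surface $X$ there are $Y$ and $z\in A^2(Y)\setminus 2A^2(Y)$ with $K_X\times z=0$.
\end{corollary}

\subsection{Constant torsion classes}

Theorem \ref{thm:Enriques} is an instance of a general criterion. Let $X$ be a smooth complex projective variety with $H^1(X,\mathcal O_X)=0$, and put $T:=\NS(X)_{\tors}=\Pic(X)_{\tors}$. We call $\lambda\in T$ \emph{constant over $\kappa$} if there are a smooth projective $\kappa$-variety $W$, a torsion line bundle $L$ on $W$, and a rational map $f:X\dashrightarrow W_\C$ with $\lambda=f^\ast L$. These classes form a subgroup $T_\kappa\subset T$.

\begin{theorem}\label{thm:criterion}
Let $X$ be a smooth complex projective variety with $H^1(X,\mathcal O_X)=0$, and let $\kappa\subset\C$ be algebraically closed.
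\begin{enumerate}
\item For every smooth projective variety $Y$ over $\kappa$, the kernel of the exterior product map $T\otimes A^i(Y)\to A^{i+1}(X\times Y)$ maps to zero in
$$(T/T_\kappa)\otimes \bigl(A^i(Y)/A^i(Y)_{\tors}\bigr).$$
\item There are a smooth projective variety $Y$ over $\kappa$, an integer $i$, and a generator $z$ of a direct summand $\Z$ of $A^i(Y)$, such that
$$\{\lambda\in T\mid \lambda\times z=0\}=T_\kappa .$$
\end{enumerate}
\end{theorem}

We do not know whether torsion in $A^i(Y)$ has to be excluded in (1); see Theorem \ref{thm:pg=0} for a case where it does not. All torsion groups in this paper have finite exponent. We leave open whether the Griffiths group of a single complex variety can contain torsion of unbounded order.

\subsection{Outline of the argument}

We do not use refined unramified cohomology or Brauer groups.

For Theorem \ref{thm:JC} we degenerate $JC$ and keep $X$ fixed. Following Bloch and Esnault \cite{BE}, we detect non-divisibility by Abel--Jacobi classes modulo a step of the coniveau filtration. We bound that step by specializing $JC$ to a torus, an idea which goes back to Gabber \cite{gabber}. Unlike the $p$-adic bound of \cite{BE}, this requires nothing of $X$. Since $\lambda$ is torsion, we need the Ceresa class to be primitive at every prime, including $2$. We deduce this from work of Hain, Johnson and Morita. The passage from one cycle to infinitely many is Nori's isogeny argument \cite{nori}, also used in \cite{totaro}.

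For the injectivity statements we spread out a relation over a semi-stable model of $X$ and intersect it with curves in a singular fibre. For torsion points on elliptic curves, degenerate fibres are used in a related way in \cite{schoen-product} and \cite[Proposition 5.2]{AS}. We never have to construct a degeneration: a class which no singular fibre detects turns out to be constant.

To kill a constant class, we make it algebraically trivial on a torsor under a power of an elliptic curve with multiplicative reduction. Such curves were used against the integral Hodge conjecture in \cite{BO,CT}. We then take a Weil restriction of the torsor to projective space, where the diagonal has a K\"unneth decomposition.

\section{Preliminaries}

\subsection{Conventions}
Varieties are integral. We write $\bar A^i(Y):=A^i(Y)/A^i(Y)_{\tors}$, and $N^1(Y)$ for the group of divisors modulo numerical equivalence. Over an algebraically closed field, algebraically trivial cycles form a divisible subgroup of $\CH^i$, so that $A^i/n=\CH^i/n$. The groups $A^i$ and $\Griff^i$ of a smooth projective variety do not change under extensions of algebraically closed fields, and we omit such extensions from the notation. For specialization maps on Chow groups we refer to \cite[\S 20.3]{fulton}.

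\subsection{Coniveau and Abel--Jacobi classes}
Let $K$ be a field containing $\C$; we ignore Tate twists. Let $W$ be a smooth variety over $K$, and put $\bar W:=W_{\bar K}$. The subgroup $N^jH^m(\bar W,\Z/n)$ of \'etale cohomology consists of the classes that vanish outside a closed subset of codimension at least $j$. By purity, it is zero for $m<2j$.

Let $y$ be a codimension $i$ cycle on $W$ whose class in $H^{2i}(\bar W,\Z/n)$ vanishes. The Hochschild--Serre spectral sequence gives a class
$$\aj(y)\in H^1(K,H^{2i-1}(\bar W,\Z/n)).$$
Up to sign, it is represented by $\sigma\mapsto \sigma u-u$, where $u\in H^{2i-1}(\bar W\setminus|y|,\Z/n)$ is any class whose boundary is the class of $y$ with supports, see \cite[\S 9]{jannsen}. The following observation is from \cite{BE}.

\begin{lemma}\label{lem:BE}
If $y$ is divisible by $n$ in $\CH^i(\bar W)$, then $\aj(y)$ maps to zero in $H^1(K,H^{2i-1}(\bar W,\Z/n)/N^{i-1})$.
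\end{lemma}

\begin{proof}
Choose a closed subset $Z\subset W$ of codimension at least $i-1$ which contains $|y|$ and such that $y$ is divisible by $n$ in the Chow group of $\bar Z$. The class of $y$ in $H^{2i}_{\bar Z}(\bar W,\Z/n)$ is then zero. Hence $u$ agrees outside $\bar Z$ with some $v\in H^{2i-1}(\bar W,\Z/n)$. It follows that $(\sigma u-u)-(\sigma v-v)\in N^{i-1}$ for all $\sigma$.
\end{proof}

\subsection{Semi-stable families}\label{subsec:ss}
Let $\kappa\subset\C$ be algebraically closed. Let $f:\mathcal X\to B$ be a surjective projective morphism of smooth $\kappa$-varieties with connected fibres. We call $f$ \emph{semi-stable} if it is smooth outside a simple normal crossing divisor of $B$ whose preimage is a simple normal crossing divisor, and if, locally, suitable coordinates of $B$ pull back to products of disjoint sets of coordinates of $\mathcal X$. In particular, $f$ is flat with reduced fibres.

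We use semi-stable reduction in the following form. Let $X$ be a smooth projective geometrically connected variety over a finitely generated extension $K$ of $\kappa$. After a finite extension of $K$, there is a semi-stable morphism $\mathcal X\to B$, with $B$ projective and $\kappa(B)=K$, whose generic fibre has a birational morphism to $X$. This is \cite{KKMS} if $\dim B=1$, and the main theorem of \cite{ALT} in general.

If $B$ is a curve, the sheaves $R^if_\ast\mathcal O_{\mathcal X}$ of a semi-stable family are locally free and commute with base change \cite{steenbrink}.

\section{The Ceresa class modulo $n$}

Let $H$ be the first integral homology group of a curve of genus three. Let $\theta$ be the intersection form, and fix a symplectic basis $a_i,b_i$ with $a_i\cdot b_i=1$. A \emph{frame} is an ordered basis of a Lagrangian direct summand of $H$. The group $\Sp(H)$ acts transitively on frames. Put
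$$V:=\Lambda^3H^\vee/(\theta\wedge H^\vee).$$
This is a torsion-free quotient of the third cohomology of the Jacobian. For any abelian group $M$, elements of $M\otimes V$ can be evaluated on frames.

\begin{lemma}\label{lem:frames}
An element of $M\otimes V$ which takes the same value on all frames is zero.
\end{lemma}

\begin{proof}
Represent the element by an alternating form $\omega$ with values in $M$. The frames
\begin{equation}\label{eq:three-frames}
(a_1,a_2,a_3),\quad (a_1,a_2,b_3),\quad (a_1,a_2,a_3+b_3)
\end{equation}
show that the common value is zero. So $\omega(e_1,e_2,e_3)=0$ whenever $e_i\in\{a_i,b_i\}$. For $\{i,j,k\}=\{1,2,3\}$, the frame $(b_j+b_k,a_j-a_k,e_i)$ then gives $\omega(a_j,b_j,e_i)=\omega(a_k,b_k,e_i)$. Call this value $\mu(e_i)$. Then $\omega=\theta\wedge\mu$.
\end{proof}

Let $\Gamma$ be the fundamental group of the moduli stack $\mathcal M_{3,1}$ of pointed curves. The Ceresa cycles $C-C^-$ in the universal Jacobian define a class $c\in H^1(\Gamma,V)$. Its restriction to the Torelli group is $\pm2\tau$, where $\tau$ is the Johnson homomorphism with values in $V$; see \cite[(6.3)]{hain} and \cite[\S 1]{HR}. The map $\tau$ is surjective \cite{johnson}.

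\begin{proposition}\label{prop:primitive}
For every $n\geq1$, the image of $c$ in $H^1(\Gamma,V/n)$ has order $n$.
\end{proposition}

The point at the prime $2$ is that Morita's half-integral extension of $\tau$ to the mapping class group \cite{morita} cannot be made integral. We check this directly.

\begin{proof}
By Lemma \ref{lem:frames}, $(V/\ell)^\Gamma=0$ for each prime $\ell$. Hence $H^1(\Gamma,V)$ is torsion-free. Since $H^1(\Gamma,V)/n$ injects into $H^1(\Gamma,V/n)$, it suffices to show that $c$ is not divisible by any prime. For odd primes, this follows by restriction to the Torelli group.

Suppose that $c=2c'$. Then $c'$ restricts to $\pm\tau$. We pull $c'$ back to the mapping class group $\Gamma'$ of a surface with one boundary component. This group acts on the fundamental group $F$ of that surface, which is free with abelianization $H$. Put
$$w(x,x';y,z):=(x\cdot y)(x'\cdot z)-(x\cdot z)(x'\cdot y).$$
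Consider functions $s:F\times H\times H\to\Q$ which are bilinear and alternating in the last two variables and satisfy
\begin{equation}\label{eq:s}
s(\gamma\gamma',y,z)=s(\gamma,y,z)+s(\gamma',y,z)+\tfrac12w([\gamma],[\gamma'];y,z).
\end{equation}
They exist because $F$ is free, and they form a torsor under $P:=\Hom(H\otimes\Lambda^2H,\Q)$. The value of $s$ on the commutator of $\gamma$ and $\gamma'$ is $w([\gamma],[\gamma'];y,z)$. Thus $s$ is integral on $[F,F]$, where it induces the usual isomorphism $[F,F]/[F,[F,F]]\simeq\Lambda^2H$. By the definition of the Johnson homomorphism, the cocycle $g\mapsto gs-s$ restricts to it on the Torelli group, up to sign.

Let $\bar P$ be the quotient of $P$ by the forms that vanish on all frames. As cocycles with values in $\bar P$, the maps $g\mapsto gs-s$ and $\pm c'$ agree on the Torelli group. Their difference is a cocycle of $\Sp(H)$. It is a coboundary, because the central element $-1$ acts by $-1$ on the $\Q$-vector space $\bar P$. After changing $s$ by an element of $P$, we may therefore assume that $gs-s$ is integral on frames for all $g\in\Gamma'$.

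Now $f([\gamma],y,z):=s(\gamma,y,z)\bmod\Z$ is a well-defined function $H^3\to\Q/\Z$ that is constant on frames. By \eqref{eq:three-frames}, it vanishes on frames. We expand it using \eqref{eq:s}. The frame $(b_2+b_3,a_2-a_3,b_1)$ gives
$$f(b_2,a_2,b_1)-f(b_3,a_3,b_1)=0 .$$
Next, take the alternating sum over $u,v\in\{0,1\}$ of the values of $f$ on the frames
$$(a_1+ub_2+vb_3,\ y,\ z),\qquad y=a_2+ub_1,\quad z=a_3+vb_1 .$$
Only the terms that involve both $u$ and $v$ survive. We have $w(a_1,b_2;y,z)=v$, $w(a_1,b_3;y,z)=-u$ and $w(b_2,b_3;y,z)=1$. Hence
$$f(b_2,a_2,b_1)-f(b_3,a_3,b_1)+\tfrac12=0 .$$
The two equations contradict each other.
\end{proof}

\section{Products with very general Jacobians}

In this section, $X$ is any smooth complex projective variety. Let $K:=\C(\mathcal M_{3,1})$, let $C$ be the generic pointed curve over $K$, and let $J$ be its Jacobian. Since $H^\ast(\bar J,\Z/n)$ is a free $\Z/n$-module, the K\"unneth formula gives a Galois equivariant map
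\begin{equation}\label{eq:Kuenneth}
H^{2i+3}(X\times\bar J,\Z/n)\longrightarrow H^{2i}(X,\Z/n)\otimes V .
\end{equation}

\begin{proposition}\label{prop:coniveau}
The map \eqref{eq:Kuenneth} vanishes on $N^{i+1}H^{2i+3}(X\times \bar J,\Z/n)$.
\end{proposition}

\begin{proof}
We degenerate $C$ to a stable curve with only rational components. This gives a strictly henselian discrete valuation ring $R\supset\C$, with fraction field algebraic over $K$, and a semi-abelian model $\mathcal J$ of $J$ over $R$ with special fibre $\Gm^3$.

Smooth morphisms are locally acyclic. So for every smooth $R$-scheme, proper or not, there is a specialization map $sp$ from the cohomology of the geometric generic fibre to that of the special fibre. It is a ring homomorphism and commutes with pullbacks. For $\mathcal J$ it is given in degree one by the restriction map
$$\Hom(\bar J[n],\Z/n)\longrightarrow\Hom(\mu_n^3,\Z/n)=H^1(\Gm^3,\Z/n).$$
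Here the toric part $\mu_n^3\subset\bar J[n]$ is a Lagrangian direct summand \cite[Exp.\ IX, \S 2]{SGA7}.

Let $\gamma\in H^{2i+3}(X\times\bar J,\Z/n)$ vanish outside a closed subset $Z$ of codimension at least $i+1$. We may assume that $Z$ is defined over $K$. Its closure in $X\times\mathcal J$ is flat over $R$, so it meets the special fibre in codimension at least $i+1$. Applying $sp$ to the complement, we find
$$sp(\gamma)\in N^{i+1}H^{2i+3}(X\times\Gm^3,\Z/n).$$

For a smooth variety $W$, the residue $H^m(W\times\Gm,\Z/n)\to H^{m-1}(W,\Z/n)$ along $W\times\{0\}$ preserves $N^{i+1}$. Indeed, if a closed subset of $W\times \Gm$ has codimension at least $i+1$, then its closure in $W\times\mathbb A^1$ meets $W\times\{0\}$ in codimension at least $i+1$. So the threefold residue of $sp(\gamma)$ lies in $N^{i+1}H^{2i}(X,\Z/n)=0$.

Up to sign, this residue is the value of the image of $\gamma$ under \eqref{eq:Kuenneth} on a basis of $\mu_n^3$. The group $\Gal(\bar K/K)$ preserves $N^{i+1}$, acts trivially on the cohomology of $X$, and surjects onto $\Sp(H/n)$. The image of $\gamma$ therefore vanishes on all frames, and Lemma \ref{lem:frames} applies.
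\end{proof}

\begin{corollary}\label{cor:Ceresa}
Let $\alpha\in A^i(X)$. If $\alpha\times(C-C^-)$ is divisible by $n$ in $A^{i+2}(X\times\bar J)$, then $\cl(\alpha)=0$ in $H^{2i}(X,\Z/n)$.
\end{corollary}

\begin{proof}
We have $\aj(\alpha\times(C-C^-))=\cl(\alpha)\times\aj(C-C^-)$. By Lemma \ref{lem:BE} and Proposition \ref{prop:coniveau},
$$\cl(\alpha)\otimes c=0\in H^1(K,H^{2i}(X,\Z/n)\otimes V).$$
The Galois group of $K$ surjects onto the profinite completion of $\Gamma$. So $c$ has order $n$ in $H^1(K,V/n)$ by Proposition \ref{prop:primitive}. Hence every homomorphism $H^{2i}(X,\Z/n)\to\Z/n$ kills $\cl(\alpha)$.
\end{proof}

\begin{theorem}\label{thm:independent}
Let $C\subset \CP^2_\C$ be a quartic that is very general with respect to $X$, and fix a prime $\ell$. There are classes $z_1,z_2,\ldots\in\Griff^2(JC)$ with the following property. If $n$ is prime to $\ell$, if $\alpha_1,\dots,\alpha_m\in A^i(X)$, and if
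$$\sum_j\alpha_j\times z_j\in nA^{i+2}(X\times JC),$$
then $\cl(\alpha_j)=0$ in $H^{2i}(X,\Z/n)$ for all $j$.
\end{theorem}

\begin{proof}
Let $X$ be defined over a countable algebraically closed field $\kappa$ over which $C$ is generic. Then $X$ and $C$ are defined over an algebraic closure of $\kappa(\mathcal M_3)$. This field also embeds into an algebraic closure $k$ of $\C(\mathcal M_3)$. We may thus replace $C$ by the geometric generic curve over $k$.

Let $\mathfrak H$ be the Siegel space of genus three. Let $K_\infty\subset k$ be the union of the function fields of the quotients $\mathcal A_3(N)$ of $\mathfrak H$, for $N\geq 3$, and let $J$ now denote the universal abelian threefold over $K_\infty$. We recall two facts from \cite{nori,totaro}.

First, the Torelli map $\mathcal M_3(N)\to\mathcal A_3(N)$ has degree two, and it is branched along the hyperelliptic divisor, whose preimage in $\mathfrak H$ we denote by $\mathcal H$. It defines a quadratic extension $K_1/K_\infty$. The Galois group of $K_1$ fixes $[C]\in A^2(J_k)$, and the other elements of $\Gal(k/K_\infty)$ send $[C]$ to $[C^-]$.

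Second, each $g\in\Sp_6(\Z[1/\ell])$ induces an automorphism of $K_\infty$, which we extend to $k$. Let $J_g$, $C_g$ and $K_g$ be the corresponding conjugates of $J$, $C$ and $K_1$. Then $K_g$ is branched along $g^{-1}\mathcal H$. There is an isogeny $\phi_g:J\to J_g$ over $K_\infty$, of $\ell$-power degree, that multiplies the polarization by an integer $d_g$.

The group $\Sp_6(\Z[1/\ell])$ is dense in $\Sp_6(\R)$. So we can choose $g_0=1,g_1,g_2,\dots$ such that $g_j^{-1}\mathcal H$ is not contained in the closure of the union of its predecessors. The fields $K_{g_j}$ are then linearly disjoint over $K_\infty$. Pick $\sigma_j\in\Gal(k/K_\infty)$ which acts nontrivially on $K_{g_j}$ and trivially on all the others. For $j\geq1$, the class
$$z_j:=\phi_{g_j}^\ast[C_{g_j}]-d_{g_j}^2[C]$$
is homologically trivial.

Apply $1-\sigma_j$ to the given relation, and push forward along $\phi_{g_j}$. We find that
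$$\deg(\phi_{g_j})\cdot\alpha_j\times(C_{g_j}-C_{g_j}^-)$$
is divisible by $n$. The degree is prime to $n$, and $C_{g_j}$ is conjugate to $C$ over $\C$. So Corollary \ref{cor:Ceresa} gives $\cl(\alpha_j)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:JC}]
Put $T:=\NS(X)_{\tors}=H^2(X,\Z)_{\tors}$. We apply Theorem \ref{thm:independent} with a prime $\ell$ that does not divide $|T|$. If $\sum\lambda_j\times z_j$ is divisible by an integer $n$ prime to $\ell$, then each $\lambda_j$ lies in $T\cap nH^2(X,\Z)=nT$. The case $n=|T|$ shows that our map is injective. As $\ell T=T$, we also see that its image is a pure subgroup. A pure subgroup of finite exponent is a direct summand \cite[Theorem 7]{kaplansky}.
\end{proof}

\section{Torsion line bundles in a degeneration}\label{sec:local}

Let $\kappa\subset\C$ be algebraically closed and let $(B,0)$ be a smooth pointed curve over $\kappa$, with generic point $\eta$. Let $\mathcal X\to B$ be semi-stable of relative dimension at least two, and smooth away from the fibre $X_0=\sum_jD_j$. We assume that $H^1(X_\eta,\mathcal O)=0$.

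Let $\mathcal L_r$ be finitely many line bundles on $\mathcal X$ with
$$n\mathcal L_r\sim\sum_ja_{rj}D_j .$$
Let $Y$ be a smooth projective $\kappa$-variety and let $z_r\in\CH^i(Y)$. We put
$$\zeta:=\sum_r\mathcal L_r\times z_r\in \CH^{i+1}(\mathcal X\times Y),\qquad z_{jk}:=\sum_r(a_{rk}-a_{rj})z_r\in \CH^i(Y).$$

\begin{proposition}\label{prop:local}
In this situation, the following holds for all $j,k$.
\begin{enumerate}
\item If $\zeta$ is algebraically trivial on $X_{\bar\eta}\times Y$, then $z_{jk}\in n\bar A^i(Y)$.
\item Assume that the smooth fibres $X_t$ are surfaces with $p_g=0$, and that $n$ kills $H_1(X_t(\C),\Z)$. If $\zeta$ is divisible by $n$ in $\CH^{i+1}(X_\eta\times Y)$, then $z_{jk}\in nA^i(Y)$.
\end{enumerate}
\end{proposition}

Both parts use the following pairing. Let $\beta$ be a complete curve in a smooth variety $W$, with normalization $\tilde\beta$. Pulling back to $\tilde\beta\times Y$ and pushing forward to $Y$ gives a map $\langle\beta,-\rangle:\CH^{i+1}(W\times Y)\to A^i(Y)$. We extend it linearly in $\beta$. For a line bundle $L$ and a smooth connected projective divisor $\iota:D\hookrightarrow W$, the projection formula gives
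\begin{equation}\label{eq:pairing}
\langle\beta,L\times z\rangle=(\beta\cdot L)\,z,\qquad \langle\beta,\iota_\ast w\rangle=(\beta\cdot D)\,w|_{\{pt\}\times Y}.
\end{equation}
The second identity uses that zero-cycles of equal degree on $D$ are algebraically equivalent.

Let $\Delta$ be the dual complex of $X_0$, with coboundary $\delta$. Its edges are the components $S$ of the intersections $D_j\cap D_k$, for $j<k$, oriented from $j$ to $k$. Put $\mathcal N:=\bigoplus_jN^1(D_j)$, and define
$$\rho:C^1(\Delta,\Z)\longrightarrow\mathcal N,\qquad e\longmapsto\sum_Se(S)\bigl([S]_{D_j}-[S]_{D_k}\bigr).$$

\begin{lemma}\label{lem:rho}
The map $\rho$ is injective.
\end{lemma}

\begin{proof}
Fix an ample line bundle. We give the real cochains of $\Delta$ the inner product for which the simplices are orthogonal, with squared length the degree of the corresponding stratum. Let $\delta^\ast$ be the adjoint of $\delta$.

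Suppose $\rho(e)=0$. Taking degrees on each $D_j$ gives $\delta^\ast e=0$. Now fix $S\subset D_j\cap D_k$. Restrict the relations on $D_j$ and on $D_k$ to $S$, and subtract them. The triple point formula says that $N_{S/D_j}+N_{S/D_k}=-\sum_{S'}[S']$, where $S'$ runs through the components of triple intersections in $S$. So we get
$$\sum_{S'}(\delta e)(S')\,[S']=0\in N^1(S),$$
where each triangle $S'$ is oriented compatibly with $S$. Taking degrees gives $\delta^\ast\delta e=0$, and hence $\delta e=0$. Thus $e$ is harmonic. But $H^1(\Delta,\kappa)$ injects into $H^1(X_0,\mathcal O)$, which is zero by Section \ref{subsec:ss}. Therefore $e=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}(1)]
The curves on the $D_j$ generate a subgroup of finite index $m_1$ in $\Hom(\mathcal N,\Z)$. By Lemma \ref{lem:rho}, there are $m_2\geq1$ and $\rho':\mathcal N\to C^1(\Delta,\Z)$ with $\rho'\rho=m_2$.

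The class $\zeta$ is divisible by $m_1m_2$ in $\CH^{i+1}(X_{\bar\eta}\times Y)$, so its specialization is divisible by $m_1m_2$ in $\CH_\ast(X_0\times Y)$. There is an exact sequence \cite[Example 1.8.1]{fulton}
$$\bigoplus_S\CH_\ast(S\times Y)\longrightarrow\bigoplus_j\CH_\ast(D_j\times Y)\longrightarrow\CH_\ast(X_0\times Y)\longrightarrow0 .$$
Hence, modulo $m_1m_2$, the tuple $(\zeta|_{D_j\times Y})_j$ is the image of a tuple $(w_S)_S$. The classes $w_S|_{\{pt\}\times Y}$ form a cochain $y\in C^1(\Delta,\bar A^i(Y))$. Let $\nu_r\in\mathcal N$ be the tuple of restrictions of $\mathcal L_r$, and put
$$\xi:=\sum_r\nu_r\otimes z_r-\rho(y)\in\mathcal N\otimes\bar A^i(Y).$$
By \eqref{eq:pairing}, the pairing of $\xi$ with any curve is divisible by $m_1m_2$. As $\bar A^i(Y)$ is torsion-free, $\xi$ is divisible by $m_2$.

View $a_r=(a_{rj})_j$ as a $0$-cochain. Since $X_0$ restricts trivially to each $D_j$, we have $n\nu_r=\rho(\delta a_r)$. Applying $\rho'$ to $n\xi$ shows that
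$$m_2\Bigl(\sum_r\delta a_r\otimes z_r-ny\Bigr)$$
is divisible by $nm_2$. So $z_{jk}\in n\bar A^i(Y)$ whenever $D_j$ meets $D_k$. The general case follows because $\Delta$ is connected.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}(2)]
We may extend scalars to $\C$. We first show that $H_2(X_0,\Z)$ is generated by algebraic curves. Consider the cokernel of $\bigoplus_jH_2(D_j,\Z)\to H_2(X_0,\Z)$. By the Mayer--Vietoris spectral sequence, it is an extension of a subgroup of $H_0$ of the triple points by a subgroup of $H_1$ of the disjoint union of the double curves. So it is torsion-free. Its rank is the dimension of the weight piece $W_1H^2(X_0,\Q)$. This is zero, because
$$\operatorname{gr}_F^0H^2(X_0,\C)=H^2(X_0,\mathcal O)=0$$
by Section \ref{subsec:ss}. The same vanishing gives $H^2(D_j,\mathcal O)=0$. Hence $H_2(D_j,\Z)$ is generated by curves, and so is $H_2(X_0,\Z)$.

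Let $\mathcal U\subset\mathcal X(\C)$ be the preimage of a small disc around $0$, and put $\mathcal U^\ast:=\mathcal U\setminus X_0$. The homology sequence of the pair reads
$$H_2(X_0,\Z)\longrightarrow\bigoplus_j\Z\longrightarrow H_1(\mathcal U^\ast,\Z).$$
The first map takes intersection numbers with the $D_j$. The second sends the $j$-th basis vector to a small loop around $D_j$. As $X_0$ is reduced, the difference of two such loops maps to zero in the homology of the punctured disc. It therefore comes from $H_1(X_t,\Z)$ and is killed by $n$. So for $j\neq k$ there is an algebraic $1$-cycle $\beta$ on $X_0$ with $\beta\cdot D_k=n$ and $\beta\cdot D_j=-n$, which is orthogonal to the other components. In particular, $\beta\cdot\mathcal L_r=a_{rk}-a_{rj}$.

By assumption, $\zeta$ is congruent modulo $n$ to a cycle supported on finitely many closed fibres. By \eqref{eq:pairing}, we conclude that $z_{jk}=\langle\beta,\zeta\rangle\in nA^i(Y)$.
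\end{proof}

\section{A vanishing theorem for exterior products}

\begin{theorem}\label{thm:vanishing}
Let $W$ be a smooth projective variety of dimension $d\geq2$ over an algebraically closed field $\kappa$ of characteristic zero, and put $i:=2+3+\dots+d$. There are a smooth projective $\kappa$-variety $Y$, a class $z\in A^i(Y)$, and a homomorphism $\epsilon:A^i(Y)\to\Z$ with $\epsilon(z)=1$, such that
$$\lambda\times z=0\in A^{i+1}(W\times Y)\qquad\text{for all }\lambda\in\NS(W)_{\tors}.$$
\end{theorem}

\begin{proof}
\textbf{Step 1.} Construction of $Y$ and $z$.

Choose $n$-torsion line bundles $L_1,\dots,L_s$ which generate $\NS(W)_{\tors}$. They define a torsor $\tilde W\to W$ under $G:=(\Z/n)^s$. Choose also a finite flat morphism $\pi:W\to\CP^d$. By spreading out, we find a discrete valuation ring $R\subset\kappa$, of residue characteristic $p>0$ prime to $2n$, over which these data extend. That is, we get a smooth projective $R$-scheme $\mathcal W$, a $G$-torsor $\tilde{\mathcal W}\to\mathcal W$, and a finite flat morphism $\mathcal W\to\CP^d_R$.

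Let $\mathcal E$ be the smooth locus of the projective Weierstrass model $y^2=x(x-1)(x-p)$ over $R$. It is a smooth commutative group scheme whose generic fibre $E$ is an elliptic curve and whose geometric special fibre is $\Gm$. As $\mathcal E[n]$ is \'etale, we may assume after an \'etale extension of $R$ that $\mathcal E$ contains the constant group scheme $\Z/n$. Put
$$\mathcal P:=(\tilde{\mathcal W}\times_R\mathcal E^s)/G,\qquad \mathcal U:=\operatorname{Res}_{\mathcal W/\CP^d_R}(\mathcal P).$$
The morphism $\mathcal P\to\mathcal W$ is a quasi-projective $\mathcal E^s$-torsor. So the Weil restriction $\mathcal U$ exists, is smooth and quasi-projective over $\CP^d_R$, and commutes with base change; see \cite[\S 7.6]{BLR} and \cite[A.5.8]{CGP}.

Let $P$ and $U$ be the base changes to $\kappa$. The geometric generic fibre of $U\to\CP^d$ is a power of $E$, so $U$ is irreducible. Let $Y_1\to\CP^d$ be a smooth projective compactification of $U\to \CP^d$, defined over the algebraic closure of the fraction field of $R$. Put $Y:=Y_1^{d-1}$. Let $H_r\in A^1(Y)$ be the pullback of the hyperplane class through the $r$-th factor, and define
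$$z:=\det\bigl(H_r^{\,d-j}\bigr)_{1\leq r\leq d-1,\ 0\leq j\leq d-2}\in A^i(Y).$$

\smallskip\noindent
\textbf{Step 2.} We have $\lambda\times z=0$.

The $G$-torsor $\tilde W\times E^s\to P$ is pulled back from $W$, and also from the abelian variety $E^s/G$. Hence each $L_a$ is, on $P$, the pullback of a torsion line bundle on an abelian variety. So $\lambda$ vanishes in $\NS(P)$.

Consider $Z:=W\times_{\CP^d}Y_1\subset W\times Y_1$. It is finite and flat over $Y_1$, so each of its components meets $W\times U$. The universal property of the Weil restriction gives a $W$-morphism $W\times_{\CP^d}U\to P$. Each component of $Z$ thus has a resolution which maps to $P$ over $W$. By the projection formula, $\lambda\cdot[Z]=0$ in $A^\ast(W\times Y_1)$.

The class $[Z]$ is the pullback of the diagonal of $\CP^d$. Let $h:=\pi^\ast\mathcal O(1)$. The zero-cycle $\lambda h^{d-1}$ has degree zero, so it is algebraically trivial. We obtain
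$$\sum_{j=0}^{d-2}H_r^{\,d-j}\cdot\lambda h^j=0\qquad(1\leq r\leq d-1)$$
in the commutative ring $A^\ast(W\times Y)$. Multiplication with the adjugate matrix gives $z\cdot\lambda=0$.

\smallskip\noindent
\textbf{Step 3.} Construction of $\epsilon$.

We denote geometric special fibres by a subscript $0$. The $\Gm^s$-torsor $P_0\to W_0$ is induced from a $G$-torsor, so it is given by torsion line bundles $M_1,\dots,M_s$. Thus $U_0$ is the open subset of the vector bundle $\bigoplus_a\pi_\ast M_a$ which consists of the tuples of sections that vanish nowhere on the given fibre of $\pi$.

It follows that $U_0^{d-1}$ is open in a vector bundle $\mathcal V$ over $Q:=(\CP^d)^{d-1}$. Its complement is a finite union of closed subsets of the following kind. Let $W'\to Q$ be the base change of $\pi$ along one of the projections. Let $\mathcal V'$ be the kernel of the evaluation map $\mathcal V_{W'}\twoheadrightarrow M_a$, and take the image of the proper morphism $\mathcal V'\to\mathcal V$.

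Every cycle class on $\mathcal V'$ is pulled back from $W'$. Its pushforward to $\mathcal V_{W'}$ is therefore a multiple of $c_1(M_a)$, and hence torsion. So all cycles supported on the complement of $U_0^{d-1}$ are torsion in $\CH^\ast(\mathcal V)=\CH^\ast(Q)$. This group is torsion-free, and we conclude that $\CH^\ast(U_0^{d-1})=\CH^\ast(Q)$.

Over the algebraic closure of the fraction field of $R$, restriction and specialization now give
$$\CH^i(Y)\longrightarrow\CH^i(U^{d-1})\longrightarrow\CH^i(U_0^{d-1})=\CH^i(Q).$$
Let $\epsilon$ be the coefficient of $H_1^dH_2^{d-1}\cdots H_{d-1}^2$. It takes values in $\Z$, so it kills the divisible subgroup of algebraically trivial cycles and descends to $A^i(Y)$. By the definition of $z$, we have $\epsilon(z)=1$.
\end{proof}

\section{Proof of Theorems \ref{thm:Enriques} and \ref{thm:criterion}}

In this section, $\kappa\subset\C$ is algebraically closed and $X$ is a smooth complex projective variety with $H^1(X,\mathcal O_X)=0$. We assume that $T=\Pic(X)_{\tors}$ is nonzero, as otherwise there is nothing to prove, and we let $n$ be its exponent. Both $T$ and $T_\kappa$ are birational invariants.

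\begin{proposition}\label{prop:global}
Let $Y$ be a smooth projective $\kappa$-variety and let $\xi\in T\otimes A^i(Y)$.
\begin{enumerate}
\item If $\xi$ maps to zero in $A^{i+1}(X\times Y)$, then there is a homomorphism $\res:T\to(\Z/n)^N$ with $\ker(\res)\subset T_\kappa$, such that $\xi$ maps to zero in $(\Z/n)^N\otimes\bar A^i(Y)$.
\item If $X$ is a surface with $p_g=0$ and $\xi$ maps to zero in $A^{i+1}(X\times Y)/n$, then the same holds with $A^i(Y)$ in place of $\bar A^i(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\xi=\sum\lambda_r\otimes z_r$. In case (2), the cycle $\sum\lambda_r\times z_r$ is divisible by $n$ in the Chow group. Choose a finitely generated extension $K\subset\C$ of $\kappa$ over which $X$, the elements of $T$, and the given algebraic equivalence or divisibility are defined. By Section \ref{subsec:ss}, after enlarging $K$ and modifying $X$ birationally, $X$ comes from the generic fibre of a semi-stable morphism $f:\mathcal X\to B$ with $B$ projective and $\kappa(B)=K$. The given relation spreads out over a dense open subset $B^\circ\subset B$.

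Extend $\lambda\in T$ to a line bundle $\mathcal L$ on $\mathcal X$. Then $n\mathcal L\sim\sum_Da_DD$, where $D$ runs through the prime divisors that do not dominate $B$. As $f$ is flat with reduced fibres, each $D$ is a component of multiplicity one of $f^\ast b$, for a prime divisor $b\subset B$. If $D$ and $D'$ lie over the same $b$, the class of $a_D-a_{D'}$ in $\Z/n$ depends only on $\lambda$. There are only finitely many such pairs with $D\neq D'$. These classes define $\res:T\to(\Z/n)^N$.

Suppose $\res(\lambda)=0$. After twisting $\mathcal L$ by a vertical divisor, we have $n\mathcal L\sim f^\ast M$ for a line bundle $M$ on $B$. There is a finite surjection $B'\to B$ on which $M=nM'$ for a line bundle $M'$ \cite[Lemma 2.1]{BG}. Let $W$ be a resolution of the main component of $\mathcal X\times_BB'$ which does not change the generic fibre. Then $\mathcal L-M'$ is a torsion line bundle on $W$. It restricts to $\lambda$ on $X$, which is a fibre of $W_\C\to B'_\C$. Hence $\lambda\in T_\kappa$.

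Finally, fix a prime divisor $b\subset B$. Choose a smooth curve in $B$ that meets $B^\circ$ and is transverse to $b$ at a general point $0$. Near $0$, the restriction of $f$ to this curve is a family as in Section \ref{sec:local}. Its smooth fibres are deformations of $X$, so their first homology is dual to $T$ and is killed by $n$. Proposition \ref{prop:local} now gives the claimed vanishing for all components of $\res$ which belong to $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\xi$ lie in the kernel in (1), and let $\res$ be as in Proposition \ref{prop:global}(1). The group $\bar A^i(Y)$ is flat. So $\xi$ vanishes in $(T/\ker(\res))\otimes\bar A^i(Y)$, and hence in $(T/T_\kappa)\otimes\bar A^i(Y)$.

For (2), taking products gives a single smooth projective $\kappa$-variety $W$, of dimension at least two, and a map $X\dashrightarrow W_\C$ along which all of $T_\kappa$ is pulled back. Let $Y$, $z$ and $\epsilon$ be as in Theorem \ref{thm:vanishing}. Pulling back to a resolution of the rational map and pushing forward to $X$, we get $\lambda\times z=0$ for $\lambda\in T_\kappa$. Conversely, suppose $\lambda\times z=0$. By (1), $\lambda\otimes z$ vanishes in $(T/T_\kappa)\otimes\bar A^i(Y)$. Applying $\epsilon$ gives $\lambda\in T_\kappa$.
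\end{proof}

\begin{theorem}\label{thm:pg=0}
Let $X$ be a smooth complex projective surface with $p_g=q=0$ and $T\simeq(\Z/n)^s$. Then $T_\kappa=0$ if and only if the exterior product map
$$T\otimes A^i(Y)\longrightarrow A^{i+1}(X\times Y)/n$$
is injective for all $i$ and all smooth projective $\kappa$-varieties $Y$.
\end{theorem}

\begin{proof}
Assume $T_\kappa=0$, and let $\xi$ lie in the kernel. The map $\res$ from Proposition \ref{prop:global}(2) is injective. It is split, since $T$ is an injective $\Z/n$-module. Hence $\xi=0$. The converse follows from Theorem \ref{thm:criterion}(2).
\end{proof}

It remains to compute $T_\kappa$ for the surfaces in Theorem \ref{thm:Enriques}.

\begin{proposition}\label{prop:constant}
Let $X$ be an Enriques surface or a classical Godeaux surface. If $T_\kappa\neq0$, then $X$ is defined over $\kappa$.
\end{proposition}

\begin{proof}
A generator $\lambda$ of $T\simeq\Z/\ell$ is the pullback of a torsion line bundle along a map $X\dashrightarrow W_\C$, with $W$ smooth and projective over $\kappa$. We spread out $X$ and this map over a smooth $\kappa$-variety $U$. Take any curve in $U$, and let $f:\mathcal X\to B$ be a semi-stable model of the family over a smooth projective cover $B$ of that curve.

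Pullback from $W$ gives a torsion line bundle $\mathcal L$ on $\mathcal X$ which has order $\ell$ on a general fibre. The bundle $\mathcal L^{\otimes\ell}$ is numerically trivial and given by a vertical divisor. By Zariski's lemma, it comes from $\Pic^0(B)$. After twisting by an element of $\Pic^0(B)$, we may assume that $\mathcal L$ has order $\ell$.

Let $\mathcal S\to\mathcal X$ be the associated \'etale cover. The family $g:\mathcal S\to B$ is semi-stable. Its general fibre is a K3 surface or a smooth quintic, so it has $q=0$ and $p_g=\ell-1$. The Leray spectral sequences of $f$ and $g$ give
$$\ell\chi(\mathcal O_B)=\ell\chi(\mathcal O_{\mathcal X})=\chi(\mathcal O_{\mathcal S})=\ell\chi(\mathcal O_B)+\deg R^2g_\ast\mathcal O_{\mathcal S}.$$
Thus the Hodge bundle $g_\ast\omega_{\mathcal S/B}$ has degree zero.

This degree is the integral of the Chern form of the Hodge metric \cite{peters}. That form is nonnegative, and it vanishes exactly where the derivative $H^{2,0}\to H^{1,1}$ of the period map vanishes. So this derivative is zero. By infinitesimal Torelli for K3 surfaces and for quintics \cite{griffiths}, the Kodaira--Spencer class of $g$ vanishes at a general point. The same then holds for $f$, because pullback along a finite \'etale cover is injective on the cohomology of the tangent bundle.

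The curve was arbitrary, so the family over $U$ has zero Kodaira--Spencer map at the generic point. After shrinking $U$, all fibres over $U(\C)$ are therefore isomorphic. One of them is $X$, and those over $U(\kappa)$ are defined over $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Enriques}]
Proposition \ref{prop:constant} and Theorem \ref{thm:pg=0} show that (1) implies (2). Clearly (2) implies (3). If $X$ is defined over $\kappa$, we apply Theorem \ref{thm:vanishing} with $W=X$ and $d=2$. This gives a class $z\in A^2(Y)$ that is not divisible by $\ell$ and satisfies $\lambda\times z=0$. So (3) implies (1).
\end{proof}

\begin{thebibliography}{KKMS73}

\bibitem[ALT18]{ALT} K.~Adiprasito, G.~Liu and M.~Temkin, \emph{Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem[Ale23]{Ale} T.~Alexandrou, \emph{Torsion in Griffiths groups}, arXiv:2303.04083, to appear in Algebraic Geometry.

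\bibitem[AS23]{AS} T.~Alexandrou and S.~Schreieder, \emph{On Bloch's map for torsion cycles over non-closed fields}, Forum Math. Sigma \textbf{11} (2023), arXiv:2210.03201.

\bibitem[AZ25]{AZ} T.~Alexandrou and L.~Zhou, \emph{Torsion higher Chow cycles modulo $\ell$}, arXiv:2503.20004.

\bibitem[BO20]{BO} O.~Benoist and J.~C.~Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. \textbf{95} (2020), 27--35.

\bibitem[BE96]{BE} S.~Bloch and H.~Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. \textbf{304} (1996), 303--314.

\bibitem[BG71]{BG} S.~Bloch and D.~Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. \textbf{12} (1971), 112--117.

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

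\bibitem[CT19]{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Cohomologie non ramifi\'ee dans le produit avec une courbe elliptique}, Manuscripta Math. \textbf{160} (2019), 561--565.

\bibitem[CGP15]{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

\bibitem[Ful98]{fulton} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Gab02]{gabber} O.~Gabber, appendix to J.-L.~Colliot-Th\'el\`ene, \emph{Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, Enseign. Math. \textbf{48} (2002), 127--146.

\bibitem[Gri69]{griffiths} P.~Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. \textbf{90} (1969), 460--541.

\bibitem[Hai93]{hain} R.~Hain, \emph{Completions of mapping class groups and the cycle $C-C^-$}, Contemp. Math. \textbf{150} (1993), 75--105.

\bibitem[HR01]{HR} R.~Hain and D.~Reed, \emph{Geometric proofs of some results of Morita}, J. Algebraic Geom. \textbf{10} (2001), 199--217.

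\bibitem[Jan90]{jannsen} U.~Jannsen, \emph{Mixed motives and algebraic K-theory}, Lecture Notes in Math. 1400, Springer, 1990.

\bibitem[Joh80]{johnson} D.~Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. \textbf{249} (1980), 225--242.

\bibitem[Kap69]{kaplansky} I.~Kaplansky, \emph{Infinite abelian groups}, revised ed., University of Michigan Press, 1969.

\bibitem[KKMS73]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Mor93]{morita} S.~Morita, \emph{The extension of Johnson's homomorphism from the Torelli group to the mapping class group}, Invent. Math. \textbf{111} (1993), 197--224.

\bibitem[Nor89]{nori} M.~Nori, \emph{Cycles on the generic abelian threefold}, Proc. Indian Acad. Sci. Math. Sci. \textbf{99} (1989), 191--196.

\bibitem[Pet84]{peters} C.~Peters, \emph{A criterion for flatness of Hodge bundles over curves and geometric applications}, Math. Ann. \textbf{268} (1984), 1--19.

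\bibitem[Scho92]{schoen-torsion} C.~Schoen, \emph{Some examples of torsion in the Griffiths group}, Math. Ann. \textbf{293} (1992), 651--679.

\bibitem[Scho00]{schoen-product} C.~Schoen, \emph{On certain exterior product maps of Chow groups}, Math. Res. Lett. \textbf{7} (2000), 177--194.

\bibitem[Schr20]{Sch} S.~Schreieder, \emph{Infinite torsion in Griffiths groups}, arXiv:2011.15047.

\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem[SV05]{SV} C.~Soul\'e and C.~Voisin, \emph{Torsion cohomology classes and algebraic cycles on complex projective manifolds}, Adv. Math. \textbf{198} (2005), 107--127.

\bibitem[Ste76]{steenbrink} J.~Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. \textbf{31} (1976), 229--257.

\bibitem[Tot16]{totaro} B.~Totaro, \emph{Complex varieties with infinite Chow groups modulo 2}, Ann. of Math. \textbf{183} (2016), 363--375.

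\end{thebibliography}

\end{document}
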